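\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{corintro}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Kummer Rigidity in Tropical K3 Dynamics]{Kummer Rigidity and Lyapunov Exponents in Tropical K3 Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
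A hyperbolic automorphism of a maximally degenerating family of K3 surfaces induces an area-preserving, piecewise linear map of the $2$-sphere. We show that its Lyapunov exponent is at most half the entropy of the complex automorphism. Equality on a set of positive area, nonsingularity of the Berkovich invariant measure, and a nonzero second derivative of the potentials each characterize the tropical Kummer examples. We also prove that in every degeneration the complex Lyapunov exponent grows at the rate given by the non-archimedean one. This confirms two predictions of Filip.
\end{abstract}

\maketitle
\noindent\hrulefill
\setcounter{tocdepth}{1}
\tableofcontents
\noindent\hrulefill

\section{Introduction}

A family of complex K3 surfaces that degenerates maximally collapses to a real $2$-sphere, and an automorphism of the family leaves behind a piecewise linear (PL), area-preserving homeomorphism of that sphere. This action was pointed out by Kontsevich--Soibelman \cite[\S6]{KS}, and its dynamics was investigated by Filip \cite{Fil}. On the Berkovich space of the family, Filip also built analogues of the currents and of the measure of maximal entropy of Cantat \cite{Can}.

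Two predictions about these objects are made in \cite[\S1.1]{Fil}. The first, drawn from computer pictures, is that the potentials of the currents are never $C^2$ outside the examples coming from the Kummer construction. The second is that the non-archimedean system governs the rate at which the complex Lyapunov exponent blows up. We establish both, the first as part of a general rigidity theorem.

\subsection{Context and results}

Let $f_t\colon X_t\to X_t$ be a family of automorphisms of projective K3 surfaces over a punctured disc, meromorphic at $t=0$. Assume that it is hyperbolic, i.e.\ that the action on the Picard group has an eigenvalue $\lambda>1$. Each $f_t$ has entropy $\log\lambda$, and a measure of maximal entropy $\mu_t$ with positive Lyapunov exponent $\chi(f_t)$. The Berkovich space $X^{an}$ carries currents $\eta_\pm$ with $f^*\eta_\pm=\lambda^{\pm1}\eta_\pm$ and an invariant probability measure $\mu^{an}=\eta_+\wedge\eta_-$.

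Replacing $t$ by a root, we assume that the family has semistable reduction. It is \emph{maximally degenerate} if its essential skeleton $B\subset X^{an}$ has dimension two. Then $B$ is a triangulated sphere with an area measure $m$, and $f$ restricts to a PL homeomorphism $f^{tr}$ of $B$ preserving $m$. Write
\[
\chi^{tr}(x)=\lim_{n\to\infty}\tfrac1n\log\|D(f^{tr})^n(x)\|
\]
for its Lyapunov exponent, defined almost everywhere. On each triangle, the potentials of $\eta_\pm$ restrict to convex functions $\phi_\pm$, which have second derivatives almost everywhere by Alexandrov's theorem.

\medskip
\paragraph{\textbf{Main results}}
The first theorem is proved in \S\S\ref{sec:second}--\ref{sec:back}.

\begin{thmintro}[Tropical Kummer rigidity]\label{thm:A}
Suppose that the family is maximally degenerate. Then $\chi^{tr}\le\frac12\log\lambda$ almost everywhere, and the following are equivalent.
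\begin{enumerate}
\item The measure $\mu^{an}$ is not singular with respect to $m$.
\item The measure $\mu^{an}$ equals $m/m(B)$.
\item The second derivative of $\phi_+$, or of $\phi_-$, is nonzero on a set of positive area.
\item We have $\chi^{tr}=\frac12\log\lambda$ on a set of positive area.
\item The map $f^{tr}$ is a \emph{tropical Kummer example}: it is PL conjugate to the map induced on $(\bR^2/\bZ^2)/\pm1$ by an affine automorphism of the torus, whose linear part has spectral radius $\sqrt\lambda$.
\end{enumerate}
\end{thmintro}

In particular, $\mu^{an}$ is singular as soon as $\sqrt\lambda$ is not a quadratic unit, or $f^{tr}$ has an \emph{elliptic island}, i.e.\ a nonempty open set on which an iterate is the identity. Together with Proposition~\ref{prop:islands}, the theorem gives the first prediction, with islands as the only exception.

\begin{corintro}
If $f^{tr}$ is not a tropical Kummer example and $\phi_+$ or $\phi_-$ is $C^2$ near an interior point of a triangle, then that point lies in an elliptic island.
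\end{corintro}

The second theorem, proved in \S\ref{sec:lyap}, applies to every type of degeneration. Here derivatives are those of the algebraic map, measured in the Fubini--Study norms of a projective embedding.

\begin{thmintro}[Degeneration of the Lyapunov exponent]\label{thm:B}
Let $\chi^{an}=\lim_n\frac1n\int\log\|Df^n\|\,d\mu^{an}$. Then, as $t\to0$,
\[
\chi(f_t)=\chi^{an}\log\tfrac1{|t|}+o\big(\log\tfrac1{|t|}\big).
\]
Moreover, there is a constant $C$ such that for all small $t$ and all $n\geq1$,
\begin{equation}\label{eq:uniform}
0\le\frac1n\int\log\|Df_t^n\|\,d\mu_t-\chi(f_t)\le\frac{C}{\sqrt n}\log\frac1{|t|}.
\end{equation}
\end{thmintro}

\paragraph{\textbf{Context and motivations}}
In complex dynamics, a measure of maximal entropy in the Lebesgue class signals a torus quotient. This is due to Zdunik \cite{Zd} for rational maps, to Berteloot--Dupont \cite{BD} on projective spaces, and to Cantat--Dupont \cite{CD} for automorphisms of projective surfaces, with a second proof on K3 surfaces by Filip--Tosatti \cite{FT}. Over a non-archimedean field, Favre--Rivera-Letelier \cite{FRL} proved a rigidity theorem in dimension one. The tropical Kummer examples are described in \cite{SV} and \cite[\S6.1]{Fil}.

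Theorem~\ref{thm:A} cannot be read off from the complex result, since its hypotheses only involve the limit $t\to0$. We do borrow two ideas from the complex case. Proposition~\ref{prop:L2} is a tropical form of the $L^2$ bound in \cite{FT}, and the renormalization in \S\ref{ssec:local} follows the plan of \cite{CD}. The passage from local to global is different, because there is no analytic continuation. It rests on the integrality of slopes and on the signature of the K3 lattice.

The analogue of Theorem~\ref{thm:B} for the sum of the exponents of an endomorphism of projective space is due to Favre \cite{Fav}. There the sum is the integral of a single function, whereas $\chi(f_t)$ is a subadditive limit. Irokawa \cite{Ir2} proved that $\mu_t\to\mu^{an}$, which gives the upper bound for $\chi(f_t)$; the lower bound needs a uniform estimate such as \eqref{eq:uniform}. For H\'enon maps the corresponding asymptotic formula is stated in \cite[Thm.~1.2]{Ir1}, and Dujardin \cite{Duj} proved continuity of the exponents. The principle that an exponent can only drop in a limit if unstable directions undergo long contractions is central in Buzzi--Crovisier--Sarig \cite{BCS}. We exclude such contractions with the Pl\"ucker formula.

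\subsection{Paper Outline}
In \S\ref{sec:general} we recall the skeleton and the potentials. Section~\ref{sec:second} proves the inequality in Theorem~\ref{thm:A} and the implications (1)$\Rightarrow$(3)$\Leftrightarrow$(4). Assuming (4), we construct an invariant flat structure on $B$ in \S\ref{sec:flat}. In \S\ref{sec:back} we lift it to the K3 surface and deduce (2) and (5). Theorem~\ref{thm:B} is proved in \S\ref{sec:lyap}, independently of Theorem~\ref{thm:A}.

\subsection{Some further questions and remarks}
\begin{enumerate}
\item Condition (5) concerns only the skeleton. We do not claim that the surfaces $X_t$ are Kummer surfaces.
\item We do not classify the cases in which $\mu^{an}$ is carried by $B$ but is singular. Nor do we determine all families with $\chi^{an}=0$; see Remark~\ref{rmk:zero}.
\end{enumerate}

\paragraph{\textbf{Some conventions}}
Potentials are convex, which is opposite to the sign convention of \cite{Fil}. We put $\rho=\sqrt\lambda$ and $\ell=\log\frac1{|t|}$. Positive constants $c,C$ may change from line to line, and do not depend on $n$ or $t$. In \S\S\ref{sec:general}--\ref{sec:back} we write $f$ for $f^{tr}$, and $Df$ is the derivative of this PL map.

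\section{General Constructions}\label{sec:general}

This section fixes the notation and extracts the convexity properties used later. From \S\ref{ssec:skeleton} to the end of \S\ref{sec:back}, the family is maximally degenerate.

\subsection{The family}

\subsubsection{Setup}
The family is a K3 surface $X$ with an automorphism $f$, defined over the field of meromorphic germs at $t=0$. We analytify over $\bC((t))$, with $|t|=e^{-1}$. Fix nef classes $\theta_\pm\in\Pic(X)_\bR$ with
\[
f^*\theta_\pm=\lambda^{\pm1}\theta_\pm,\qquad \theta_\pm^2=0,\qquad \theta_+\cdot\theta_-=1.
\]
These are the classes of $\eta_\pm$, and $\eta_\pm\wedge\eta_\pm=0$ by \cite[\S5.6]{Fil}.

\subsubsection{The hybrid space}\label{sssec:hybrid}
The space $X^{an}$ and the $X_t$, for $t$ in a small closed disc, form a compact space on which $f$ acts continuously \cite{BJ,Fav}. If $s_i$ and $s'_j$ are finitely many sections of a line bundle on $X$, the function $\ell^{-1}\log(\max|s_i|/\max|s_j'|)$ on the $X_t$ extends continuously, away from the common zeros of either family. Its value on $X^{an}$ is $\log(\max|s_i|/\max|s'_j|)$. By \cite[Thm.~1.1]{Ir2}, the measures $\mu_t$ converge weakly to $\mu^{an}$ on this space.

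\subsection{The skeleton}\label{ssec:skeleton}
For the facts in this subsection see \cite[\S6]{KS}, \cite{MN} and \cite{NX}.

\subsubsection{Triangles and tubes}
Fix a projective semistable model. The sphere $B$ is a union of triangles of its dual complex. A triangle $\sigma$ corresponds to a triple point $p_\sigma$ of the central fiber. Choose rational functions $z_1,z_2$ that are local equations at $p_\sigma$ for two of the three components. They identify the open set $U_\sigma\subset X^{an}$ of points specializing to $p_\sigma$ with $\{|z_1|,|z_2|<1,\ |z_1z_2|>|t|\}$. The map
\[
r=(-\log|z_1|,-\log|z_2|)
\]
is a proper retraction of $U_\sigma$ onto $\sigma^\circ=\{x_1,x_2>0,\ x_1+x_2<1\}$. Here $x\in\sigma^\circ$ is the point of $U_\sigma$ given by $|\sum c_kz^k|=\max|c_k|e^{-\langle k,x\rangle}$. Area, norms and integer vectors on $\sigma$ refer to the coordinates $x_1,x_2$.

\subsubsection{Integral PL functions}
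A function on $B$ is \emph{integral PL} if it is continuous and consists, on each triangle, of finitely many pieces $\langle k,x\rangle+c$ with $k\in\bZ^2$ and $c\in\bZ$. For a nonzero rational function $h$, the function $\log|h|$ is integral PL. The maps $f^{\pm1}$ are also given by integral affine maps on finitely many pieces, so $Df\in\GL_2(\bZ)$.

If $h$ is regular on $U_\sigma$, then $\log|h|$ is convex on $\sigma$ and $|h|\le|h|\circ r$. If $h$ is invertible over an open convex subset of $\sigma^\circ$, then
\begin{equation}\label{eq:unit}
h=c\,t^jz^k(1+u),\qquad c\in\bC^\times,\quad |u|<1
\end{equation}
over that subset.

\subsection{The potentials}

\subsubsection{Local weights}
Choose frames near each $p_\sigma$ for a basis of $\Pic(X)$, and hence for all line bundles. The construction of \cite[\S5.6]{Fil} gives continuous metrics on $\theta_\pm$ that are scaled by $f$. In our frames they have continuous weights $\Phi_\pm$ on $U_\sigma\cup\sigma$, with $\eta_\pm=d'd''\Phi_\pm$. Put $\phi_\pm=\Phi_\pm|_\sigma$. The metrics are limits of rescaled pullbacks of Fubini--Study metrics, and have the following two properties.
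\begin{itemize}
\item[(P1)] $\Phi_\pm$ is a uniform limit of functions $c\max_i\log|h_i|+c'$, with $c>0$ and $h_i$ regular on $U_\sigma$. So $\phi_\pm$ is convex, and $\Phi_\pm\le\phi_\pm\circ r$.
\item[(P2)] On $U_\sigma\cap f^{-n}U_{\sigma'}$, the function $\Phi_\pm\circ f^n-\lambda^{\pm n}\Phi_\pm$ is a real linear combination of functions $\log|h|$, with $h$ rational and invertible there.
\end{itemize}
Let $H_\pm$ be the Alexandrov Hessian of $\phi_\pm$. It is the density of the absolutely continuous part of the measure $D^2\phi_\pm$. By (P2), almost everywhere
\begin{equation}\label{eq:H}
f^*H_\pm=\lambda^{\pm1}H_\pm.
\end{equation}

\begin{lemma}[Test functions]\label{lem:test}
There are finitely many continuous functions $G_i$ on $B$ such that:
\begin{enumerate}
\item For all $n\in\bZ$, the function $G_i\circ f^n+\lambda^n\phi_++\lambda^{-n}\phi_-$ is convex and PL on every triangle.
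\item On each triangle, each of $x_1,x_2$ is a multiple of some $G_i-G_j$, up to an additive constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose an ample line bundle $L$ and nonzero sections $s_i$ whose ratios include the functions $z_1,z_2$ of all the triangles. The class $\theta_++\theta_-$ is big, so it equals $\epsilon[L]+[D]$ for some $\epsilon>0$ and an effective $\bR$-divisor $D$. Let $G_i$ be the logarithm of the norm of the canonical section of $D_i=\epsilon\operatorname{div}(s_i)+D$, for the metric on $\theta_++\theta_-$. It is finite and continuous on $B$, and $G_i-G_j=\epsilon\log|s_i/s_j|$ up to a constant. This gives (2).

The divisor $(f^n)^*D_i$ is effective, with class $\lambda^n\theta_++\lambda^{-n}\theta_-$. So up to a constant, the function in (1) is a positive combination of the functions $\log|h|$, where $h$ runs over the local equations of its components.
\end{proof}

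\section{Second derivatives of the potentials}\label{sec:second}

We first bound the expansion of the tropical map, and show that the Hessians $H_\pm$ detect the case of equality. We then compare $\mu^{an}$ with these Hessians.

\subsection{The tropical Lyapunov exponent}

\subsubsection{Convex approximations}
Put $w=\log\sum_ie^{G_i}$, and for $n\ge0$ let
\[
u_n=\lambda^{-n}\,w\circ f^n+\phi_++\lambda^{-2n}\phi_-=\lambda^{-n}\log\textstyle\sum_ie^{y_i},
\]
where $y_i$ are the convex PL functions of Lemma~\ref{lem:test}(1). Then $u_n$ is convex on each triangle and $u_n\to\phi_+$ uniformly. Where the $y_i$ are affine, the second derivative of $u_n$ in a direction $v$ is
\[
\lambda^{-n}\sum_{i<j}p_ip_j\,(\partial_vy_i-\partial_vy_j)^2,\qquad p_i=e^{G_i-w}\circ f^n\ge c.
\]
Since $y_i-y_j=(G_i-G_j)\circ f^n$, Lemma~\ref{lem:test}(2) gives an inequality of matrix-valued measures:
\begin{equation}\label{eq:lower}
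D^2u_n\ \ge\ c\,\lambda^{-n}(Df^n)^T Df^n\cdot m.
\end{equation}
Set $Y_n=\lambda^{-n}\|Df^n\|^2$, and $\kappa=\big(x_1x_2(1-x_1-x_2)\big)^2$ on each triangle.

\begin{proposition}[An $L^2$ bound]\label{prop:L2}
We have $\int_B\kappa Y_n\,dm\le C$. Consequently $\chi^{tr}\le\log\rho$ almost everywhere.
\end{proposition}
\begin{proof}
The weight $\kappa$ vanishes to second order on $\partial\sigma$. So $\int_\sigma\kappa\,\Delta u_n=\int_\sigma u_n\,\Delta\kappa$, which is bounded, and \eqref{eq:lower} gives the first claim. The second follows from the Borel--Cantelli lemma.
\end{proof}

\begin{proposition}[The case of equality]\label{prop:equality}
Up to null sets, the set $E=\{\chi^{tr}=\log\rho\}$ coincides with $\{H_+\ne0\}$ and with $\{H_-\ne0\}$.
\end{proposition}
\begin{proof}
The maps $f$ and $f^{-1}$ have the same exponent almost everywhere, so it suffices to treat $H_+$. By \eqref{eq:H}, the set $\{H_+\neq0\}$ is invariant, and on it $\|Df^n\|^2\ge\lambda^n\|H_+\|/\|H_+\circ f^n\|$. Poincar\'e recurrence shows that it is contained in $E$.

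Suppose that the invariant set $E'=E\cap\{H_+=0\}$ has positive area. By the subadditive ergodic theorem, $\int_{E'}\log Y_n\,dm\ge0$ for every $n$. The function $\log\kappa$ is integrable, and $\int\log^+(\kappa Y_n)\,dm\le C$ by Proposition~\ref{prop:L2}. Hence the negative part of $\log(\kappa Y_n)$ has bounded integral over $E'$, and so $Y_n\ge c$ on at least half of $E'$.

The positive semidefinite matrices
\[
Q_n=\mathbf 1_{E'}\,\lambda^{-n}(Df^n)^TDf^n/\max(1,Y_n)
\]
are therefore bounded, with $\int\operatorname{tr}Q_n\,dm\ge c$. Let $Q$ be a weak-$*$ limit in $L^\infty$. It is nonzero and carried by $E'$, and \eqref{eq:lower} gives $D^2\phi_+\ge c\,Q\cdot m$. This contradicts $H_+=0$ on $E'$.
\end{proof}

\begin{proposition}[Islands]\label{prop:islands}
If $\phi_+$ or $\phi_-$ is affine on an open disc $W\subset\sigma^\circ$, then an iterate of $f$ is the identity on any smaller disc $W'\Subset W$.
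\end{proposition}
\begin{proof}
Say $\phi_+$ is affine. For $n\ge0$, the functions $G_i\circ f^n+\lambda^{-n}\phi_-$ are convex and uniformly bounded on $W$, hence uniformly Lipschitz on $W'$. By Lemma~\ref{lem:test}(2), the matrices $Df^n$ are uniformly bounded on $W'$. So the affine pieces of all the maps $f^n|_{W'}$ come from a finite set of integral affine maps. Every point of $W'$ is then periodic, with bounded period.
\end{proof}

\subsection{The measure on the skeleton}

\subsubsection{Monge--Amp\`ere operators}
We use the following facts from \cite[\S5]{CLD}; see also \cite{Vil}. The continuous functions that are locally uniform limits of smooth psh functions form a class stable under maxima. It contains $\Phi_\pm$, and also $\phi\circ r$ for any convex $\phi$. On this class the operator $(d'd''\,\cdot\,)^2$ is local, and continuous under locally uniform convergence. Finally, $(d'd''(\phi\circ r))^2=2\MA_\bR(\phi)$, where $\MA_\bR(\phi)$ is the real Monge--Amp\`ere measure on $\sigma^\circ$.

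Put $\Phi=\Phi_++\Phi_-$ and $\phi=\phi_++\phi_-$, so that $(d'd''\Phi)^2=2\mu^{an}$.

\begin{proposition}[Comparison of measures]\label{prop:MA}
On $\sigma^\circ$ we have $\mu^{an}\le\MA_\bR(\phi)$. If $\mu^{an}$ is not singular with respect to $m$, then $m(E)>0$.
\end{proposition}
\begin{proof}
We use the usual contact set argument of pluripotential theory. The function $\max(\Phi+\epsilon,\phi\circ r)$ equals $\Phi+\epsilon$ on an open neighborhood of $\sigma^\circ$, so its Monge--Amp\`ere measure dominates $2\mu^{an}|_{\sigma^\circ}$. By (P1), it converges uniformly to $\phi\circ r$ as $\epsilon\to0$. This gives the inequality.

The absolutely continuous part of $\MA_\bR(\phi)$ is $\det(H_++H_-)\,m$ by \cite[\S4]{McC}. It vanishes outside $E$, by Proposition~\ref{prop:equality}.
\end{proof}

\section{Constructing a flat structure}\label{sec:flat}

In this section and the next we assume that $m(E)>0$. In \S\ref{ssec:local} we find an open rectangle on which both potentials are quadratic. In \S\ref{ssec:global} we show that its iterates define a flat structure on the whole sphere, with finitely many singularities.

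\subsection{A flat rectangle}\label{ssec:local}

\subsubsection{The invariant frame}
By recurrence, a measurable function whose modulus is multiplied by a constant $\ne1$ under $f$ vanishes almost everywhere. So \eqref{eq:H} forces $\det H_\pm=0$. On $E$ we can write $H_+=\alpha^2$ and $H_-=\beta^2$ for nonzero covectors, defined up to sign, with
\[
f^*\alpha=\pm\rho\,\alpha,\qquad f^*\beta=\pm\rho^{-1}\beta.
\]
For the same reason, $\alpha$ and $\beta$ are almost nowhere proportional. Let $e^u,e^s$ be the dual frame, so that $Df$ multiplies $e^u$ by $\pm\rho$ and $e^s$ by $\pm\rho^{-1}$. Define the boxes
\[
Q(x;p,q)=x+[-p,p]\,e^u(x)+[-q,q]\,e^s(x).
\]

\subsubsection{Avoiding the break lines}
Let $\Gamma\subset B$ be a finite union of segments, containing the edges of the triangles and their images under $f^{\pm1}$. We choose it so that, off $\Gamma$, the maps $f^{j}$ and the functions $\phi_\pm\circ f^j-\lambda^{\pm j}\phi_\pm$ are locally affine for $j=\pm1$. Let $\delta_0(x)$ be the supremum of the $p$ such that $Q(x;p,p)$ avoids $\Gamma$.

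The function $\log\dist(\cdot,\Gamma)$ is integrable, so it is $o(|n|)$ along almost every orbit. The same is true of $\log|e^u|$ and $\log|e^s|$. Indeed, their increments along orbits are bounded, and have zero Birkhoff average by recurrence. Hence $\inf_{n\in\bZ}\rho^{|n|}\delta_0(f^nx)>0$ for almost every $x\in E$.

We can therefore choose $\delta>0$ and a set $P\subset E$ of positive area, inside one open triangle, such that:
\begin{itemize}
\item $\delta_0(f^nx)>\delta\rho^{-|n|}$ for all $x\in P$ and $n\in\bZ$.
\item The second order Taylor expansions of $\phi_\pm$ hold uniformly at the points of $P$ (by Egorov's theorem).
\item With a choice of signs, the frame is very close to a constant one on $P$, and the diameter of $P$, measured in that frame, is very small compared with $\delta$.
\item Every point of $P$ returns to $P$ infinitely often, in the future and in the past.
\end{itemize}

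\begin{lemma}[Affine returns]\label{lem:box}
If $x$ and $f^nx$ lie in $P$, with $n\ge0$, then $f^n$ maps $Q(x;\delta\rho^{-n},\delta)$ affinely onto $Q(f^nx;\delta,\delta\rho^{-n})$. The functions $\phi_\pm\circ f^n-\lambda^{\pm n}\phi_\pm$ are affine on the first box.
\end{lemma}
\begin{proof}
At time $k$ the box has half-widths $\delta\rho^{k-n}$ and $\delta\rho^{-k}$. Both are smaller than $\delta_0(f^kx)$, by the first property of $P$ applied to $f^nx$ and to $x$. So the box never meets $\Gamma$.
\end{proof}

\begin{proposition}[Local rigidity]\label{prop:local}
There is an open rectangle $R\Subset\sigma^\circ$, in suitable linear coordinates $a,b$, on which $\phi_+=a^2/2$ and $\phi_-=b^2/2$ up to affine functions.
\end{proposition}
\begin{proof}
\emph{Step 1: the potentials along the axes.} Let $x\in P$. We claim that for $|s|\le\delta$,
\begin{equation}\label{eq:axes}
\phi_+(x+se^u)-s^2/2\quad\text{and}\quad\phi_+(x+se^s)\quad\text{are affine in }s.
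\end{equation}
Take large $n$ with $y=f^{-n}x\in P$. Up to affine functions of $s$, Lemma~\ref{lem:box} and the Taylor expansion at $y$ give
\[
\phi_+(x+se^u)=\lambda^n\phi_+\big(y\pm s\rho^{-n}e^u(y)\big)=s^2/2+o(1).
\]
Likewise, if $f^nx\in P$ then $\phi_+(x+se^s)=O(\lambda^{-n})$ up to an affine function. A uniform limit of affine functions is affine, so \eqref{eq:axes} follows. The same statement holds for $\phi_-$, with $e^u$ and $e^s$ exchanged.

\smallskip
\emph{Step 2: crossing the axes.} We claim that
\begin{equation}\label{eq:cross}
\alpha_y(e^u(x))=1=\beta_y(e^s(x))\qquad\text{for all }x,y\in P.
\end{equation}
Put $v=e^u(x)$ and $q=\alpha_y(v)$, so $q$ is close to $1$. The line $x+\bR v$ meets $y+\bR e^s(y)$ at a point $z$ close to $x$ and $y$. Take large $n$ with $y'=f^ny\in P$, and put $h=\delta\rho^{-n}/2$. By \eqref{eq:axes} at $x$,
\[
\phi_+(z+hv)+\phi_+(z-hv)-2\phi_+(z)=h^2.
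\]
These three points lie in $Q(y;\delta\rho^{-n},\delta)$. Their images under $f^n$ are within $O(\rho^{-n})$ of the points $y'\pm\frac12q\delta\,e^u(y')$ and $y'$. By Lemma~\ref{lem:box}, the uniform continuity of $\phi_+$, and \eqref{eq:axes} at $y'$, the same second difference equals $\lambda^{-n}(q^2\delta^2/4+o(1))$. Hence $q=1$. The identity for $\beta$ is symmetric.

\smallskip
\emph{Step 3: the frame is constant.} If $e^u$ takes two different values on $P$, they are linearly independent by \eqref{eq:cross}, and so they determine $\alpha_y$. Thus one of the line fields $\bR e^u$ and $\bR e^s=\ker\alpha$ is equal to a fixed line $l$ on $P$.

Every return matrix $Df^n(x)\in\GL_2(\bZ)$, with $x,f^nx\in P$ and $n>0$, has $l$ as an eigenline, with eigenvalue of modulus $\rho^{\pm n}\neq 1$. So $l$ has quadratic irrational slope, and its Galois conjugate $l'$ is the other eigenline of every return matrix. Consider the slope of the second line field with respect to the axes $l',l$. Its modulus is multiplied by $\rho^{\pm2n}$ at each return, so it vanishes almost everywhere by recurrence. After we remove a null set, both line fields are constant on $P$. By \eqref{eq:cross}, so are the vectors $e^u,e^s$.

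\smallskip
\emph{Step 4: filling in.} Let $a,b$ be linear coordinates dual to this frame. Choose points of $P$ at three heights $b_1<b_2<b_3$, and write $b_2=(1-\tau)b_1+\tau b_3$. By \eqref{eq:axes}, the function
\[
(1-\tau)\phi_+(a,b_1)+\tau\phi_+(a,b_3)-\phi_+(a,b_2)
\]
is affine in $a$ and vanishes at the abscissa of every point of $P$. So it vanishes identically. By convexity, $\phi_+$ is affine on each vertical segment from height $b_1$ to height $b_3$. Hence $\phi_+=a^2/2+pab$ there, up to an affine function, and convexity forces $p=0$. The same argument applies to $\phi_-$ between three abscissas of $P$. Take for $R$ the intersection of the two regions.
\end{proof}

\subsection{Extending to the sphere}\label{ssec:global}

\subsubsection{The flat charts}
Let $\cU=\bigcup_{n\in\bZ}f^n(R)$ and $A=\diag(\rho,\rho^{-1})$. On $f^n(R)$ define the PL chart
\[
\Psi_n=A^n\circ(a,b)\circ f^{-n}.
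\]
Almost everywhere $d\Psi_n=(\pm\alpha,\pm\beta)$. So the transition maps are PL homeomorphisms with derivatives $\diag(\pm1,\pm1)$. Two such matrices with the same determinant are equal or opposite, and opposite ones agree on no line. The transition maps are therefore locally affine.

Changing the sign of the second coordinate where necessary, we make the charts oriented. The transitions are then of the form $x\mapsto\pm x+c$, so $\cU$ is a half-translation surface, with horizontal and vertical directions $e^u$ and $e^s$.

The chart $\Psi_n$ sends the integer tangent vectors of $B$ to a fixed lattice $\Lambda_n$, equal to $A^n\Lambda_0$ up to a reflection. These define a parallel lattice $\Lambda$ on $\cU$. Since $R$ meets $f^p(R)$ for some $p\ge1$, we get $A^{2p}\Lambda_0=\Lambda_0$. Thus only finitely many lattices $\Lambda_n$ occur, and the directions $e^u,e^s$ are irrational.

\begin{lemma}[Finitely many creases]\label{lem:creases}
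There is a finite union $\Gamma'\subset B$ of segments of rational slope, containing the edges, such that all flat charts are locally affine on $\cU\setminus\Gamma'$.
\end{lemma}
\begin{proof}
For almost every $x\in\cU$, the points $f^{-n}x$ return to a compact subset of $R$ for arbitrarily large $n$. For such $n$, the chart $f^n(R)$ contains a horizontal segment centered at $x$ of flat length at least $c(x)\rho^n$. So the horizontal line through $x$ is complete in $\cU$, and similarly for the vertical one.

By Lemma~\ref{lem:test}(1) on $R$, the function $G_i+\frac12|\Psi_n|^2$ is convex in the chart $\Psi_n$. So along a complete horizontal line, parametrized by flat length $s$, the function $G_i+s^2/2$ is convex. This gives
\[
G_i(s\pm1)\ge G_i(s)\pm G_i'(s)-\tfrac12,
\]
whence $|G_i'|\le2\sup|G_i|+\frac12$. By Lemma~\ref{lem:test}(2), the vector $e^u$ is essentially bounded on $\cU$, and so is $e^s$. Since $|\det(e^u,e^s)|$ is constant on $\cU$, the covectors $\alpha,\beta$ are bounded too.

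Choose a basis for each of the finitely many lattices dual to the $\Lambda_n$. The corresponding flat coordinates on $f^n(R)$ are, up to constants, integer combinations of $x_1\circ f^{-n}$ and $x_2\circ f^{-n}$. They are thus integral PL, with slopes bounded independently of $n$. A crease of such a function lies on a line $\langle k,x\rangle=c$ with $k\in\bZ^2$ nonzero and bounded, and $c\in\bZ$. Only finitely many of these lines meet a triangle.
\end{proof}

\begin{proposition}[Global flat structure]\label{prop:global}
The set $\cU$ has full area. Its flat structure and lattice extend to a half-translation structure on $B$ with finitely many cone points, compatible with the PL structure. In flat coordinates, $f$ is affine with derivative $\diag(\pm\rho,\pm\rho^{-1})$. Every loop avoiding the cone points is homotopic, in their complement, to a loop in $\cU$.
\end{proposition}
\begin{proof}
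We may assume that $\Gamma'$ cuts $B$ into finitely many open convex polygons. Let $D$ be one that meets $\cU$. On $D\cap\cU$ the oriented frame $\pm(e^u,e^s)$ is locally constant. Let $D_0$ be the open set where it takes one given value.

For almost every $x\in D_0$ the horizontal line through $x$ is complete, and it stays straight until it leaves $D$. So the whole chord of $D$ through $x$ in the direction $e^u$ lies in $D_0$, and its endpoints lie in $\cU$. The same holds for $e^s$. The indicator of $D_0$ thus has zero distributional derivative in two directions, so $D_0$ has full area in $D$.

The direction $e^u$ is irrational, hence transverse to the sides of $D$. Therefore $\cU$ meets every edge of the subdivision that bounds $D$, and so it meets every adjacent polygon. By connectedness, it has full area in all the polygons.

Each polygon now has affine flat coordinates. Those of two adjacent polygons fit together near a point of $\cU$ on the common edge, hence along the entire open edge. Only the vertices can be singular. The map $f$ is PL with the stated derivative almost everywhere, so it is affine by the argument used for the transition maps. Finally, any loop can be approximated by a staircase made of pieces of complete horizontal and vertical lines of $\cU$.
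\end{proof}

\section{Back to the K3 surface}\label{sec:back}

Proposition~\ref{prop:global} still allows cone angles larger than $2\pi$, and it says nothing about the mass of $\mu^{an}$ away from the skeleton. To settle both points, we build a torus fibration over $\cU$ and use the intersection form of $X_t$.

\subsection{A torus fibration}

\subsubsection{Paths to the skeleton}
Let $z\in U_\sigma$. After extending the ground field, $z$ is a point with coordinates $(c_1,c_2)$. For $s\in[0,\infty]$, let $z(s)$ be the supremum seminorm on the polydisc $\{|z_j-c_j|\le e^{-s}|c_j|\}$. This defines a continuous path from $z(0)=r(z)$ to $z(\infty)=z$ inside one fiber of $r$. For a nonzero rational function $h$, the function $\log|h(z(s))|$ is piecewise affine on $[0,\infty)$.

\begin{lemma}[The potentials are toric]\label{lem:toric}
If $\phi_\pm$ is differentiable at $x\in\sigma^\circ$, then $\Phi_\pm$ is constant on $r^{-1}(x)$.
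\end{lemma}
\begin{proof}
Let $\Phi_n=c_n\max_i\log|h_{n,i}|+c_n'$ be the approximations in (P1). Their restrictions to $\sigma$ are convex and converge to $\phi_\pm$. So the diameter $d_n$ of their subdifferential at $x$ tends to zero.

Let $h$ be an $h_{n,i}$ that attains the maximum at $x$. The exponents of the terms of $h$ that dominate at $x$ form a set of diameter at most $d_n/c_n$. Take $z\in r^{-1}(x)$, and rescale the variables so that $z=(1,1)$, and $h$ so that $|h(x)|=1$. The reduction of $h$ is then a monomial times a nonzero polynomial of degree at most $2d_n/c_n$. Its order of vanishing at $(1,1)$ is at most this degree, so $\log|h(z(s))|\ge-2sd_n/c_n$.

Therefore $\Phi_n(z(s))\ge\Phi_n(x)-2sd_n$. Letting $n\to\infty$ and then $s\to\infty$ gives $\Phi_\pm(z)\ge\phi_\pm(x)$. The opposite inequality is in (P1).
\end{proof}

Put $V=r^{-1}(R)$. By the lemma, $\Phi_\pm=\phi_\pm\circ r$ on $V$. So on $R$ we have $\mu^{an}=\MA_\bR(\phi)$, and by invariance
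\begin{equation}\label{eq:density}
\mu^{an}|_{\cU}=\det(\alpha,\beta)^2\cdot m|_{\cU}.
\end{equation}
The density is constant, and determinants are normalized by the lattice $\Lambda$.

\begin{lemma}[The fibers are permuted]\label{lem:fibers}
For every $n$ we have $V\cap f^{-n}V=r^{-1}(R\cap f^{-n}R)$, and $r\circ f^n=f^n\circ r$ on this set.
\end{lemma}
\begin{proof}
Let $z\in V$, and let $J$ be the open set of $s\in[0,\infty]$ with $f^n(z(s))\in V$. On $J$, the map $y(s)=r(f^n(z(s)))$ is piecewise affine. The functions $\Phi_\pm$ are constant along $z(s)$, so by (P2) the function $\phi(y(s))=\Phi(f^n(z(s)))$ is piecewise affine too. But $\phi$ is a strictly convex quadratic polynomial on $R$. Hence $y$ is locally constant.

The fibers of $r$ are compact, so the level sets of $y$ are also closed in $[0,\infty]$. Thus either $J$ is empty, or $J=[0,\infty]$ and $y$ is constant. Comparing $s=0$ with $s=\infty$ gives the lemma.
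\end{proof}

\subsubsection{Passing to the complex fibers}\label{sssec:bundle}
For small $t$, the functions $z_1,z_2$ identify a region $V_t\subset X_t$ near $p_\sigma$ with the subset of $(\bC^\times)^2$ where $r_t=(\log|z_1|,\log|z_2|)/\log|t|$ lies in $R$. So $V_t\cong R\times T^2$. The sets $V$ and $V_t$ together form an open subset of the hybrid space, on which $r$ and $r_t$ define a continuous proper map to $R$. By compactness of the hybrid space, Lemma~\ref{lem:fibers} has the following consequences for fixed $n$, as $t\to0$.
\begin{itemize}
\item If $r_t(z)$ stays in a compact subset of $R\cap f^{-n}R$, then $f_t^n(z)\in V_t$.
\item If $r_t(z)$ and $r_t(f_t^nz)$ stay in a compact subset of $R$, then $r_t(f^n_tz)$ is $o(1)$-close to $f^n(r_t(z))$.
\end{itemize}
Moreover, $z_j\circ f^n$ is invertible over $R\cap f^{-n}R$, so locally it has the form \eqref{eq:unit}, with $u\to0$ on the complex fibers. In the coordinates $\log z_j$, the map $f_t^n$ is therefore $C^1$-close to an affine map with linear part $Df^n$.

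Consequently, finitely many of the fibrations $f^n\circ r_t\circ f_t^{-n}$ can be glued by a partition of unity. Given a relatively compact open set $S\subset\cU$, we obtain for small $t$ an open subset of $X_t$ which is a $T^2$-bundle over $S$. The first homology of its fibers is the local system $\Lambda$.

Let $F\in H_2(X_t,\bR)$ be the class of a fiber. On $V$, the regular $2$-form of $X$ is $h\,\frac{dz_1}{z_1}\wedge\frac{dz_2}{z_2}$ with $h$ invertible. Since $\sigma$ belongs to the essential skeleton, $|h|$ is constant on $\sigma$, so $k=0$ in \eqref{eq:unit}. The integral of this form over $F$ is therefore nonzero, and $F\ne0$.

\subsection{Intersection theory calculation}

\subsubsection{Cycles from loops}
Let $\tilde B\to B$ be the branched double cover on which the flat holonomy becomes trivial. By Gauss--Bonnet, $B$ has a cone point of angle $\pi$. So $\tilde B$ is a connected translation surface, of some genus $g\ge1$. On it $\alpha,\beta$ are closed $1$-forms and $\Lambda$ is constant. The deck involution $\iota$ acts by $-1$ on $\Lambda$, and also on $H_1(\tilde B)$, because $B$ is a sphere.

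By Proposition~\ref{prop:global}, a basis of $H_1(\tilde B)$ is represented by loops lying over some $S\Subset\cU$. Given such a loop $\gamma$ and $u\in\Lambda$, move a circle of class $u$ along the fibers over $\gamma$. This sweeps out a class $T(\gamma,u)\in H_2(X_t,\bR)$, well defined modulo $F$. The construction is a standard one; see for instance \cite{Rud}.

Two such cycles in general position meet only over the crossings of the projected loops. A crossing of $\gamma$ with $\gamma'$ contributes $\det(u,u')$, and a crossing of $\gamma$ with $\iota\gamma'$ contributes $\det(u,-u')$, each multiplied by the sign of the crossing. So, with one overall sign,
\begin{equation}\label{eq:int}
T(\gamma,u)\cdot T(\gamma',u')=\pm2\,(\gamma\cdot\gamma')\det(u,u'),\qquad T(\gamma,u)\cdot F=F\cdot F=0.
\end{equation}

\begin{proposition}[The cover is a torus]\label{prop:genus}
We have $g=1$, and $f$ is a tropical Kummer example.
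\end{proposition}
\begin{proof}
Let $\gamma$ and $u$ run over bases. By \eqref{eq:int}, the classes $T(\gamma,u)$ span a subspace $W$ on which the intersection form is a tensor product of symplectic forms of ranks $2g$ and $2$. So $W$ has signature $(2g,2g)$. The K3 lattice has signature $(3,19)$, whence $g=1$.

A translation surface of genus one is a flat torus, and $\iota$ is a point reflection of it. The map $f$ lifts to an affine automorphism of this torus, with spectral radius $\rho$.
\end{proof}

\subsubsection{Degrees of line bundles}
On each chart $f^n(V)$, a line bundle $L$ has a frame, obtained by transporting the chosen frame of $(f^n)^*L$. In particular $L\cdot F=0$. On an overlap, the ratio of two frames has the form \eqref{eq:unit}. Cut $\gamma$ into arcs, each contained in a chart. The degree of $L$ on $T(\gamma,u)$ is then, up to sign, the sum over the cuts of the winding numbers $\langle k,u\rangle$.

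The weights of a metric in two such frames differ by an affine function of slope $\pm k$. So the degree is the sum of the jumps of the $u$-derivative of the weight. Since $\gamma$ is closed, this is also, up to sign, the sum of the increments of that derivative along the arcs. The computation extends linearly to real classes. In every flat chart the weights of $\theta_+$ and $\theta_-$ have Hessians $\alpha^2$ and $\beta^2$. Therefore
\begin{equation}\label{eq:deg}
\theta_+\cdot T(\gamma,u)=\pm\,\alpha(u)\int_\gamma\alpha,\qquad\theta_-\cdot T(\gamma,u)=\pm\,\beta(u)\int_\gamma\beta.
\end{equation}

\begin{proposition}[Total mass]\label{prop:mass}
We have $\mu^{an}=m/m(B)$.
\end{proposition}
\begin{proof}
Identify $H_1(\tilde B,\bR)$ with the tangent plane $\bR^2$ of the torus. The torus has area $2m(B)$, so $\gamma\cdot\gamma'=\pm\det(\gamma,\gamma')/(2m(B))$. By \eqref{eq:int}, the form on $W\cong\bR^2\otimes\bR^2$ is $\pm\, m(B)^{-1}\det\otimes\det$.

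Let $\xi_\pm$ be the orthogonal projections of $\theta_\pm$ to $W$. By \eqref{eq:deg}, they are dual to $\pm\,\alpha\otimes\alpha$ and $\pm\,\beta\otimes\beta$. Hence
\[
\xi_\pm^2=0,\qquad|\xi_+\cdot\xi_-|=m(B)\det(\alpha,\beta)^2.
\]
The space $W^\perp$ has signature $(1,17)$ and contains the nonzero isotropic vector $F$. The vectors $\theta_\pm-\xi_\pm\in W^\perp$ are isotropic and orthogonal to $F$, so they are multiples of $F$. Thus $\xi_+\cdot\xi_-=\theta_+\cdot\theta_-=1$.

By \eqref{eq:density}, the set $\cU$ carries all of the probability measure $\mu^{an}$, which has constant density on it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The inequality is Proposition~\ref{prop:L2}. The implication (2)$\Rightarrow$(1) is trivial, and (1)$\Rightarrow$(4) is Proposition~\ref{prop:MA}. The equivalence (3)$\Leftrightarrow$(4) is Proposition~\ref{prop:equality}. Propositions~\ref{prop:genus} and~\ref{prop:mass} show that (4) implies (5) and (2). Finally (5)$\Rightarrow$(4), because a PL conjugacy does not change Lyapunov exponents.
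\end{proof}

\section{Degeneration of the Lyapunov exponent}\label{sec:lyap}

In this section the degeneration is arbitrary, and $Df$ is the derivative of the algebraic map. We show in \S\ref{ssec:curves} that tangent vectors to an algebraic curve are rarely contracted. In \S\ref{ssec:cocycle} we deduce \eqref{eq:uniform} and pass to the limit.

\subsection{Iterating a curve}\label{ssec:curves}

\subsubsection{Setup}\label{sssec:bounds}
Choose very ample line bundles spanning $\Pic(X)_\bR$, with Fubini--Study forms $\omega_j$ on $X_t$. Then $\omega=\sum\omega_j$ is the Fubini--Study form of a Segre embedding. Another embedding would change $\log\|Df_t^n\|$ by $O(\ell)$, uniformly in $n$, which does not affect Theorem~\ref{thm:B}.

Let $y_i$ be the homogeneous coordinates, and let $\tau,\tau'$ run over the twisted forms $y_i\,dy_j-y_j\,dy_i$. Then
\begin{equation}\label{eq:norm}
\|Df^n\|\asymp\frac{\max|(f^n)^*\tau\wedge\tau'|}{\max|\tau\wedge\tau'|}\cdot\frac{\max|y_i|^2}{\max|y_i\circ f^n|^2},
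\end{equation}
with constants independent of $t$, and with equality on $X^{an}$. Using \S\ref{sssec:hybrid}, we get three bounds for small $t$.
\begin{itemize}
\item[(a)] $\log\|Df_t^{\pm1}\|\le C\ell$.
\item[(b)] $\big|\log|\det Df_t^n|\big|\le C\ell$ for all $n$. Indeed, $f_t$ preserves $\Omega\wedge\bar\Omega$, where $\Omega$ is the regular $2$-form, and $\log(\Omega\wedge\bar\Omega/\omega^2)=O(\ell)$.
\item[(c)] Cantat's current is $\eta_{+,t}=\vartheta+dd^c\Phi_t$, with $-C\omega\le\vartheta\le C\omega$ and $|\Phi_t|\le C\ell$. Indeed, let $\vartheta$ be a combination of the $\omega_j$ in the class $\theta_+$. Then $\lambda^{-1}f_t^*\vartheta-\vartheta=dd^cu$ with $|u|\le C\ell$, and $\Phi_t=\sum_{n\geq 0}\lambda^{-n}u\circ f_t^n$.
\end{itemize}

\subsubsection{A measure on a curve}
Fix $t$ and write $f=f_t$. Let $Z\subset X_t$ be a smooth hyperplane section, and let $\nu=\eta_{+,t}|_Z/(\theta_+\cdot Z)$, a probability measure. By \cite{Can}, the class $\theta_-$ contains a unique closed positive current, so $\lambda^{-N}[f^NZ]\to(\theta_+\cdot Z)\,\eta_{-,t}$. Since $\eta_{+,t}$ has continuous potentials, it follows that
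\begin{equation}\label{eq:equi}
f^N_*\nu\longrightarrow\mu_t.
\end{equation}
Define $v_k=\log\|Df^k|_{TZ}\|$ and $\psi_N=\log\sum_{k=0}^Ne^{2(v_k-v_N)}$. The function $\psi_N\ge0$ is large exactly where the tangent to $Z$ is much shorter at time $N$ than at some earlier time.

\begin{proposition}[No long contractions]\label{prop:curve}
For all $N\geq0$ we have $\int\psi_N\,d\nu\le C\ell$.
\end{proposition}
\begin{proof}
The map $h_k=f^k|_Z$ has projective degree at most $C\lambda^k$. Let $h$ be the Segre product of $h_0,\dots,h_N$, of degree at most $C\lambda^N$. Write $\omega_h$ and $\omega_{h_k}$ for the pulled-back Fubini--Study forms. Then $\omega_h=\sum_k\omega_{h_k}$ and $\psi_N=\log(\omega_h/\omega_{h_N})$. In particular
\[
\int_Z\psi_N\,\omega_{h_N}\le\int_Z\omega_h\le C\lambda^N.
\]
For a map $h$ of degree $d$ with local lift $\tilde h$, the form $\omega_h$ has density proportional to $|\tilde h\wedge\tilde h'|^2/|\tilde h|^4$. So $dd^c$ of the logarithm of the density is the difference of a positive measure of mass $2d+2g(Z)-2$ and of $2\omega_h$; this is the Pl\"ucker formula. Applying it to $h$ and to $h_N$, we see that $dd^c\psi_N$ has total variation at most $C\lambda^N$.

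Since $\lambda^N\eta_{+,t}|_Z=h_N^*\eta_{+,t}$, the bound (c) and integration by parts give
\[
\lambda^N\int_Z\psi_N\,\eta_{+,t}=\int_Z\psi_N\,h_N^*\vartheta+\int_Z(\Phi_t\circ h_N)\,dd^c\psi_N\le C\lambda^N\ell.\qedhere
\]
\end{proof}

\subsection{The derivative cocycle}\label{ssec:cocycle}

\subsubsection{A triangular form}
Fix $N\geq0$ and $n\ge1$. On $Z$, put
\[
S_k=v_{N+k}-v_N,\qquad \Delta=\max_{0\le k\le n}(-S_k).
\]
Along the orbit of a point of $f^NZ$, use unitary frames whose first vector is tangent to the iterate of $Z$. Each step $Df$ is then upper triangular, with entries at most $e^{C\ell}$ by (a). Over the first $k$ steps, the product of the upper diagonal entries has modulus $e^{S_k}$. By (b), the product of the lower ones has modulus at most $e^{-S_k+C\ell}$. So the off-diagonal entry of $Df^n$ is at most $\sum_{k<n}e^{S_n-S_{k+1}}\,e^{C\ell}\,e^{-S_k}$, and
\begin{equation}\label{eq:tri}
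\log\|Df^n\|\circ f^N\le S_n+2\Delta+C\ell+\log(n+2).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The first inequality in \eqref{eq:uniform} is subadditivity. For the second, note that $S_0=0$ and $|S_{k+1}-S_k|\le L$, where $L=C\ell$. So $j$ steps before it reaches its maximum, $-S_k$ is at least $\Delta-jL$. Also $-S_k\le\psi_{N+k}/2$. Hence
\[
\frac{\Delta^2}{2L}\le\sum_{j\ge0}(\Delta-jL)^+\le\sum_{k=0}^n(-S_k)^+\le\frac12\sum_{k=0}^n\psi_{N+k}.
\]
Proposition~\ref{prop:curve} and the Cauchy--Schwarz inequality give $\int\Delta\,d\nu\le C\ell\sqrt n$. Integrating \eqref{eq:tri}, we find
\[
\int\log\|Df^n\|\,d(f^N_*\nu)\le\int(v_{N+n}-v_N)\,d\nu+C\ell\sqrt n.
\]
Average this over $0\le N<M$ and let $M\to\infty$. By \eqref{eq:equi}, the left side tends to $\int\log\|Df^n\|\,d\mu_t$. The first term on the right telescopes, so its upper limit is at most
\[
n\cdot\limsup_{M\to\infty}\frac1M\int\log\|Df^M\|\,d\nu.
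\]
Cutting $Df^M$ into blocks of length $p$ and using \eqref{eq:equi}, we see that this last upper limit is at most $\frac1p\int\log\|Df^p\|\,d\mu_t$ for every $p$. So it is at most $\chi(f_t)$, which proves \eqref{eq:uniform}.

For fixed $n$, formula \eqref{eq:norm} and \S\ref{sssec:hybrid} show that
\[
\frac1{\ell}\int\log\|Df_t^n\|\,d\mu_t\longrightarrow\int\log\|Df^n\|\,d\mu^{an}\qquad\text{as }t\to0.
\]
By \eqref{eq:uniform}, every limit value of $\chi(f_t)/\ell$ is therefore within $C/\sqrt n$ of $\frac1n\int\log\|Df^n\|\,d\mu^{an}$. Letting $n\to\infty$ finishes the proof.
\end{proof}

\begin{remark}[The Kummer case]\label{rmk:zero}
For a tropical Kummer example, $\chi^{an}=0$. Indeed, suppose that $x$ and $f^nx$ lie in a compact subset of $\sigma^\circ$. In the frame $z_j\partial_{z_j}$, the entries of $Df^n$ at $x$ are the logarithmic derivatives $z_k\partial_{z_k}h/h$ of the functions $h=z_j\circ f^n$. These have absolute value at most $1$ at points of $\sigma^\circ$. As $\mu^{an}$ is the area measure, recurrence gives the claim. The two theorems together thus show that $\chi(f_t)=o(\log\frac1{|t|})$ whenever $\mu^{an}$ is not singular with respect to area.
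\end{remark}

\begin{thebibliography}{BCS22}

\bibitem[BD05]{BD} F.~Berteloot and C.~Dupont, \emph{Une caract\'erisation des endomorphismes de Latt\`es par leur mesure de Green}, Comment. Math. Helv. \textbf{80} (2005).

\bibitem[BJ17]{BJ} S.~Boucksom and M.~Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. \textbf{4} (2017).

\bibitem[BCS22]{BCS} J.~Buzzi, S.~Crovisier and O.~Sarig, \emph{Continuity properties of Lyapunov exponents for surface diffeomorphisms}, Invent. Math. \textbf{230} (2022).

\bibitem[Can01]{Can} S.~Cantat, \emph{Dynamique des automorphismes des surfaces K3}, Acta Math. \textbf{187} (2001).

\bibitem[CD20]{CD} S.~Cantat and C.~Dupont, \emph{Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy}, J. Eur. Math. Soc. \textbf{22} (2020).

\bibitem[CLD12]{CLD} A.~Chambert-Loir and A.~Ducros, \emph{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, arXiv:1204.6277v1.

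\bibitem[Duj07]{Duj} R.~Dujardin, \emph{Continuity of Lyapunov exponents for polynomial automorphisms of $\bC^2$}, Ergodic Theory Dynam. Systems \textbf{27} (2007).

\bibitem[Fav20]{Fav} C.~Favre, \emph{Degeneration of endomorphisms of the complex projective space in the hybrid space}, J. Inst. Math. Jussieu \textbf{19} (2020).

\bibitem[FRL]{FRL} C.~Favre and J.~Rivera-Letelier, \emph{Rigidit\'e, expansion et entropie en dynamique non-archim\'edienne}, preprint.

\bibitem[Fil19]{Fil} S.~Filip, \emph{Tropical dynamics of area-preserving maps}, J. Mod. Dyn. \textbf{14} (2019); arXiv:1903.00794.

\bibitem[FT21]{FT} S.~Filip and V.~Tosatti, \emph{Kummer rigidity for K3 surface automorphisms via Ricci-flat metrics}, Amer. J. Math. \textbf{143} (2021).

\bibitem[Iro22]{Ir1} R.~Irokawa, \emph{Non-archimedean and hybrid dynamics of H\'enon mappings}, arXiv:2212.10851.

\bibitem[Iro24]{Ir2} R.~Irokawa, \emph{Hybrid dynamics of hyperbolic automorphisms of K3 surfaces}, arXiv:2405.12517.

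\bibitem[KS06]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, in: The unity of mathematics, Progr. Math. \textbf{244}, Birkh\"auser, 2006.

\bibitem[McC97]{McC} R.~J.~McCann, \emph{A convexity principle for interacting gases}, Adv. Math. \textbf{128} (1997).

\bibitem[MN15]{MN} M.~Musta\c{t}\u{a} and J.~Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. \textbf{2} (2015).

\bibitem[NX16]{NX} J.~Nicaise and C.~Xu, \emph{The essential skeleton of a degeneration of algebraic varieties}, Amer. J. Math. \textbf{138} (2016).

\bibitem[Rud21]{Rud} H.~Ruddat, \emph{A homology theory for tropical cycles on integral affine manifolds and a perfect pairing}, Geom. Topol. \textbf{25} (2021).

\bibitem[SV17]{SV} K.~Spalding and A.~P.~Veselov, \emph{Tropical Markov dynamics and Cayley cubic}, arXiv:1707.01760.

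\bibitem[Vil21]{Vil} C.~Vilsmeier, \emph{A comparison of the real and non-archimedean Monge--Amp\`ere operator}, Math. Z. \textbf{297} (2021).

\bibitem[Zdu90]{Zd} A.~Zdunik, \emph{Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. \textbf{99} (1990).

\end{thebibliography}

\end{document}
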